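\documentclass[12pt,twoside]{article}
\usepackage{amsmath,amssymb,a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\osc}{\operatorname{osc}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\qed}{\nolinebreak\hfill {$\Box$} \par\medbreak}
\newenvironment{proof}{\removelastskip\medskip\noindent\textbf{Proof}\quad}{\qed}

\begin{document}

\title{\Large Almost Sure Instability of Indefinite Elliptic Equilibria\\
in Three Degrees of Freedom}
\author{Claude}
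\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
An elliptic equilibrium of a Hamiltonian system is indefinite if it has
frequencies of both signs. We show that in three degrees of freedom a real
analytic indefinite elliptic equilibrium is Lyapunov unstable for almost all
frequencies and almost all Taylor coefficients of higher order. No convexity is
assumed. This proves Arnol'd's instability conjecture in three degrees of
freedom, with `typical' understood in the sense of measure.
\end{abstract}

\section{Introduction}

\noindent
Near an elliptic equilibrium in three degrees of freedom a real analytic
Hamiltonian can be written as
\begin{equation}\label{ham}
 H \;=\; \omega_1 I_1+\omega_2 I_2+\omega_3 I_3 \;+\; h.o.t.,
 \qquad I_j=\tfrac12(x_j^2+y_j^2).
\end{equation}
If the frequencies $\omega_j$ have the same sign, then $H$ is a Lyapunov
function. In the indefinite case the level $H=0$ is a cone and conservation of
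energy does not confine the motion. For non-resonant $\omega$ the Birkhoff
normal form
\[
 \omega\cdot I \;+\; \tfrac12 Q(I,I)\;+\;\cdots
\]
is integrable to all orders. Typically invariant $3$--tori fill most of a small
neighbourhood of the origin, and all solutions stay close for doubly
exponentially long times~\cite{BFN}. The tori do not divide the energy levels,
however, and Arnol'd conjectured that typical indefinite elliptic equilibria in
three or more degrees of freedom are unstable; see \cite{FPSS} for an account.
Efstathiou, Han{\ss}mann and Marchesiello~\cite{EHM} record this expectation at
the outset of their study of the $1{:}1{:}{-}2$~resonance. In their integrable
model the resonant equilibrium is unstable and detuning makes it stable. Here we
decide what happens without integrability.

Call $\omega$ of \emph{Roth type} if for every $\eta>0$ there is $c_\eta>0$ with
$|k\cdot\omega|\ge c_\eta|k|^{-2-\eta}$ for all $k\in\Z^3\setminus\{0\}$.
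Throughout, $|k|=|k_1|+|k_2|+|k_3|$. Almost every $\omega$ is of Roth type. Put
$z_j=(y_j+\ii x_j)/\sqrt2$. Given a real analytic $H^0$ of the form~\eqref{ham}
and an integer $n_0\ge3$, let
\begin{equation}\label{random}
 H^\xi \;=\; H^0+\sum_P \xi_P P ,
\end{equation}
where $P$ runs through the basis formed by the real and imaginary parts of the
monomials in $z,\bar z$ of degree at least~$n_0$. The $\xi_P$ are independent
and uniformly distributed in $[-w_P,w_P]$, with weights
$c^{\deg P}\le w_P\le C^{\deg P}$ for some $c,C>0$.

\begin{theorem}\label{main}
Let $\omega$ be of Roth type, with entries of both signs. There is a set
$\mathcal Q$ of full measure in the symmetric $3\times3$ matrices with the
following property. If $H^0$ has frequency vector $\omega$ and twist matrix
$Q\in\mathcal Q$, and if $n_0\ge5$, then for almost every $\xi$ the origin is
Lyapunov unstable for~$H^\xi$. More precisely, there is a neighbourhood of the
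origin that is left by solutions on the level $H^\xi=0$ starting arbitrarily
close to the origin.
\end{theorem}

\noindent
The coefficients of the monomials $I_iI_j$ act on $Q$ by translation, so
Fubini's theorem gives the following.

\begin{corollary}\label{prevalent}
For $\omega$ as above, $n_0=3$ and every $H^0$, the origin is almost surely
unstable. In particular, instability is prevalent in the sense of~\cite{HSY}
among the Hamiltonians~\eqref{ham} with frequency vector $\omega$ that are
holomorphic and bounded on a given polydisc.
\end{corollary}

\begin{remark}
The parameters of the normal form in~\cite{EHM} give arbitrary $\omega$ and~$Q$.
Hence, for almost all values of these parameters, the stability gained by
detuning is destroyed by almost all terms of arbitrarily high order.
\end{remark}

\noindent
In the smooth category Douady~\cite{Dou} showed that unstable equilibria are
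dense, and Kaloshin, Mather and Valdinoci~\cite{KMV} treated generic resonant
fixed points with convex twist. Non-resonant analytic examples are due to
Fayad~\cite{Fay}. Fayad, Paradela, Saprykina and Seara~\cite{FPSS} approximate
integrable analytic Hamiltonians in five or more degrees of freedom by unstable
ones. For nearly integrable systems, generic diffusion is known in the smooth
convex case~\cite{BKZ,KZ}, and the recent preprint~\cite{Gul} treats Baire
generic analytic perturbations without convexity. These diffusion theorems
concern finitely many resonances and perturbations adapted to them. An unstable
non-resonant equilibrium needs diffusion along infinitely many resonances of one
fixed Hamiltonian.

Near the equilibrium the harmonic $k$ has size at most $|I|^{(1/2-o(1))|k|}$,
and a single random coefficient gives the matching lower bound. Thus the order
of a resonance determines its strength, and we can choose a path to the
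equilibrium on which two resonances of equal strength never compete. This use of
lower bounds, together with averaging at small loss of analyticity, follows
Biasco and Chierchia~\cite{BC}. Along the path we use normally hyperbolic
cylinders and Birkhoff's theorem, as Moeckel~\cite{Moe} did. The comparison of
two parameter values in lemma~\ref{generic} is an idea of Gelfreich and
Turaev~\cite{GT}, and the dichotomy between isolated and non-isolated extrema
goes back to Cheng and Yan~\cite{CY}. Switching between cylinders is a
variational step in the convex case~\cite{BKZ,KZ}; here it needs a different
argument. Passages near a separatrix and through Diophantine twistless circles
also occur in~\cite{Gul}.

Section~\ref{Kinematics} fixes the path and the normal forms.
Section~\ref{Dynamics} describes the motion along a simple resonance and
section~\ref{Double} the passage into a stronger one. The theorem is proved in
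section~\ref{Instability}, and section~\ref{Conclusions} lists what remains
open. The construction of the path is deferred to the appendix.

\section{Kinematics}\label{Kinematics}

\noindent
We work at \emph{scale} $r$, meaning that all three actions are comparable
to~$r$, and $o(1)$ refers to $r\to0$. Put
\[
 L=\log(1/r),\qquad \rho=\ee^{-L^2}.
\]
A quantity is \emph{polynomial} if it is bounded by $r^{-C}$ and \emph{moderate}
if it is bounded by $\exp(r^{-C})$, for some $C$ independent of~$r$. It is
\emph{negligible} if it is eventually smaller than $\exp(-r^{-C})$ for
every~$C$. For instance $\exp(-\rho^{-1/3})$ is negligible. An event is
\emph{rare} if its probability is~$O(r)$.

\subsection{Resonances}

\noindent
Birkhoff normalization up to an order comparable to $L^5$, on the complex ball
of radius $L^{-20}$, leaves a remainder $O(\exp(-cL^5))$, see~\cite{GDFGS}. The
transformation is $z+O(|z|^2)$ and involves only coefficients of
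degree~$O(L^5)$. In polar co-ordinates $z_j=\sqrt{I_j}\,\ee^{\ii\vartheta_j}$ we
obtain $H=h(I)+f(I,\vartheta)$ with
\begin{equation}\label{birkhoff}
 \|f\|_s:=\sum_k \sup_I|f_k(I)|\,\ee^{|k|s}\;\le\;\ee^{-L^4},
 \qquad s=(\tfrac12-o(1))L ,
\end{equation}
the supremum being taken over complex actions at scale~$r$.

Let $Q$ be non-degenerate on $\omega^\perp$. Then the frequency ratios
$\Omega=(\partial_1h,\partial_2h)/\partial_3h$ are co-ordinates on $\{h=0\}$.
The plane $\omega^\perp$ meets the open positive octant. Hence there is a sector
in the $\Omega$--plane, with vertex $\Omega_0=(\omega_1,\omega_2)/\omega_3$,
whose points at distance $r$ from $\Omega_0$ belong to actions at scale~$r$.

A primitive $k\in\Z^3$ defines the line $k\cdot(\Omega,1)=0$. Let $\cL_\Omega$
be the lattice of all vectors resonant at~$\Omega$. Given $\varepsilon>0$, a
primitive $k\in\cL_\Omega$ is \emph{dominant} at $\Omega$ if
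\[
 |k'|\ge(1+\varepsilon)|k| \qquad\text{for all } k'\in\cL_\Omega\setminus\Z k .
\]
It is \emph{admissible} at $\Omega$ if it is dominant, or if it forms a basis of
$\cL_\Omega$ together with a dominant vector.

\begin{proposition}\label{path}
For some $\varepsilon>0$ the sector contains a polygonal path converging
to~$\Omega_0$ with the following properties. Each edge at scale $r$ has length
at most $cr$ and lies on the line of a vector $k$ with $|k|\le r^{-1/3+o(1)}$.
This vector is dominant in the interior of the edge and admissible at its end
points. There are $r^{-o(1)}$ edges at scale~$r$, and their end points are
rational with polynomial denominators.
\end{proposition}

\noindent
The proof is given in appendix~\ref{appendix}. The path depends only on $\omega$
and~$Q$. The next lemma defines~$\mathcal Q$.

\begin{lemma}\label{twist}
Almost every $Q$ is non-degenerate on $\omega^\perp$ and has the following
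property. If $k,k'\ne0$ are resonant at points within $O(r)$ of $\Omega_0$ and
$|k|,|k'|\le r^{-1/3+o(1)}$, then
\[
 |k|,\,|k'|=r^{-1/3+o(1)},\qquad |Q(k,k')|=r^{-2/3+o(1)} .
\]
\end{lemma}

\begin{proof}
Fix a small $\eta>0$ and consider the $k\ne0$ with $|k|\le r^{-1/3-\eta}$ and
$|k\cdot\omega|\le r^{2/3-2\eta}$. The Roth condition gives
$|k|\ge r^{-1/3+2\eta}$. Applied to differences it shows that there are
$O(r^{-5\eta})$ such vectors. For one pair, the $Q$ in a bounded set with
$|Q(k,k')|\le r^{11\eta}|k||k'|$ have measure $O(r^{11\eta})$. Sum over all
pairs and over dyadic~$r$, apply the Borel--Cantelli lemma and let $\eta\to0$.
\end{proof}

\noindent
The same estimate holds with $Q$ replaced by $D^2h=Q+O(r)$.

\subsection{Averaging}

\noindent
We use the following form of the normal form lemma, compare~\cite{Poe,BC}.

\begin{lemma}\label{averaging}
Let $|k\cdot\nabla h|\ge\varrho$ on the complex $\varrho$--neighbourhood of a
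set of actions, for all $k$ in a symmetric set $\mathcal N\subset\Z^3$. Let
$\Pi$ delete the harmonics in $\mathcal N$. Given $N$ and $0<\sigma<s$, put
$\epsilon_0=c\varrho^2\sigma N^{-2}$. If $\|f\|_s\le\epsilon_0$, then $N$
averaging steps turn $h+f$ into $h+f_*$ on the $\varrho/2$--neighbourhood, with
\[
 \|f_*-\Pi f\|_{s-\sigma}\le\|f\|_s^2/\epsilon_0,\qquad
 \|f_*-\Pi f_*\|_{s-\sigma}\le2^{-N}\|f\|_s .
\]
The mapping $f\mapsto f_*$ is holomorphic. It is local in $I$ and does not
depend on the widths.
\end{lemma}

\begin{proof}
In each step remove $u=(1-\Pi)f$ by the flow of a generator of norm at most
$\|u\|/\varrho$, giving up the widths $\varrho/2N$ and $\sigma/N$. By Cauchy's
inequalities the new terms have norm at most
$CN^2\varrho^{-2}\sigma^{-1}\|f\|\,\|u\|$. For small $c$ the norms of the
successive $u$ decrease geometrically, and summation gives both estimates.
\end{proof}

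\noindent
We apply this to~\eqref{birkhoff} with $\varrho\ge\rho^2$, $N\le\rho^{-1}$ and
$\sigma=1$. The harmonics of $f_*$ then satisfy
\begin{equation}\label{upper}
 |f_{*k}|\le r^{(1/2-o(1))|k|}.
\end{equation}
For a lower bound let $n=|k|=r^{-1/3+o(1)}$ and $k\notin\mathcal N$. Let
$\xi_k\in\mathbb C$ be the coefficient of the monomial of degree $n$ with
harmonic~$k$. The Birkhoff transformation does not depend on $\xi_k$ and
multiplies this monomial by $1+O(n\sqrt r)$. Apply lemma~\ref{averaging} and
Cauchy's inequality again, now with $s=2/n$ and $\sigma=1/n$. On the strip of
width $1/n$ this gives
\begin{equation}\label{derivative}
 \frac{\partial f_*}{\partial\xi_k}
 \;=\;\prod_j I_j^{|k_j|/2}\,
 \bigl(\ee^{\ii k\cdot\vartheta}+O(r^{1/7})\bigr),
\end{equation}
and the complex conjugate formula for $\bar\xi_k$.

\begin{lemma}\label{lower}
Let $G(x,\xi)$ be complex valued, with $x$ in an interval of polynomial length
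and $|\partial_xG|\le r^{(1/2-o(1))n}$. Suppose that for each $x$ the real
derivative of $G$ with respect to $\xi_k$ is $1+o(1)$ times a similarity of
ratio $r^{(1/2+o(1))n}$ that does not depend on~$\xi_k$. Then
$\min_x|G|\ge r^{(1/2+o(1))n}$ outside a rare event.
\end{lemma}

\begin{proof}
Fix the other coefficients. For each $x$ the probability of $|G|\le2g$ is at
most $g^2r^{-(1+o(1))n}$. A net of $g^{-1}r^{(1/2-o(1))n}$ points controls
all~$x$. The total probability $g\,r^{-(1/2+o(1))n}$ is at most $\ee^{-n}$ for a
suitable $g=r^{(1/2+o(1))n}$.
\end{proof}

\noindent
Finally we reduce to the zero level. Choose a basis $(k,k',k'')$ of $\Z^3$ of
polynomial size with $|k''\cdot\nabla h|^{-1}$ polynomial. Let $(\psi,\theta,t)$
be the corresponding angles and $(y,J,e)$ the conjugate actions. Solving $H=0$
for $e=-\cH(y,\psi,J,\theta,t)$ gives a Hamiltonian that is periodic in the new
time~$t$. The Hessian of its integrable part is the restriction of $D^2h$ to the
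tangent plane of $\{h=0\}$, divided by $k''\cdot\nabla h$. The
bounds~\eqref{upper} persist, since $\|\cdot\|_s$ is an algebra norm.

\section{Dynamics}\label{Dynamics}

\subsection{Cylinders}

\noindent
A \emph{cylinder} is a compact invariant manifold $M\cong\T^2\times[0,1]$ in the
zero level that extends to a locally invariant, symplectic, normally hyperbolic
manifold with one-dimensional strong leaves $W^{u}(x)$, $W^s(x)$. We require the
inner rates to be so weak that $M$, the hypersurfaces $W^{u,s}(M)$ and their
foliations have a large fixed number of derivatives. The inner flow is given by
a time-periodic Hamiltonian in co-ordinates $(\theta,J,t)$.

A \emph{torus} of $M$ is an invariant Lipschitz graph $J=\gamma(\theta,t)$; we
also write $\gamma$ for its section at $t=0$. It is \emph{minimal} if all its
orbits are dense in it. The cylinder has \emph{twist} if an iterate of the period
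mapping is a twist mapping. A transverse intersection of a leaf of $W^u(M)$ with
$W^s(M)$ defines a local symplectic \emph{scattering mapping}, which takes the
base point of the unstable leaf to that of the stable leaf~\cite{DLS}.

We use these classical facts.
\begin{itemize}
\item Normally hyperbolic manifolds and their leaves persist, depend smoothly on
the system once a cut-off is fixed, and satisfy the inclination lemma. They
contain all orbits that remain nearby~\cite{HPS}.
\item For an area preserving twist mapping, the frontier of an invariant open
annulus adjacent to a boundary circle is a Lipschitz graph (Birkhoff). If the
mapping is exact and $\delta$--close, in a high norm, to an integrable one with
unit twist, then invariant graphs have slope $O(\sqrt\delta)$, and minimal ones
exist with gaps $O(\sqrt\delta)$ (Moser). See~\cite{Her}.
\end{itemize}

\begin{lemma}\label{generic}
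Almost surely, the following hold for all cylinders.
\begin{itemize}
\item[(i)] No arc of an unstable leaf lies in the stable manifold of a cylinder,
and no arc of a stable leaf lies in an unstable manifold.
\item[(ii)] The stable leaves of one inner orbit carry at most two homoclinic
orbits along which they are tangent to $W^u(M)$.
\item[(iii)] Every torus has irrational rotation number.
\item[(iv)] No scattering mapping takes an arc of a torus $\gamma$ onto an arc
of $\gamma$ whose interior meets the minimal set of~$\gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
The pairs consisting of a Hamiltonian and a cylinder form a separable space, so
it suffices to work near one pair. Polynomials of order at least $n_0$ are dense
in every $C^k$ on compact sets not containing the origin. Hence a submersion
property obtained with smooth perturbations also holds, locally, for finitely
many of the~$\xi_P$, and Fubini's theorem applies.

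In (i), the vanishing of a defining function of $W^s$ and of its first three
derivatives along a leaf imposes four conditions on the three-dimensional space
of orbits in $W^u(M)$. In (ii), three tangent homoclinic orbits impose six
conditions on five unknowns. Both sets of conditions are made independent by
perturbations supported near points of the orbits. In the same way, almost
surely no inner periodic orbit has multiplier $1$ and there are no inner saddle
connections. A torus with rational rotation number would consist of such orbits.
This gives (iii).

For (iv) let $f$ be the period mapping and $\sigma$ the scattering mapping.
Choose three small disjoint discs $B_0,B_1,B_2$ about points of the minimal set
in the image arc. Every orbit in $\gamma$ visits each $B_j$ within some number
$n$ of steps. Countably many choices of $\sigma$, the discs, the range of
$\theta$ on the arc, $n$ and the Lipschitz constant suffice, so we fix them.

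A perturbation supported near the homoclinic points leaves $f$ unchanged and
varies $\sigma$ along an arbitrary Hamiltonian vector field~\cite{DLS}. So for
every $\eta>0$ there are two polynomial directions along which $f$ varies with
speed at most $\eta$, while $\sigma$ varies with Hamiltonians $P_1,P_2$ such
that $|P_i-\delta_{ij}|\le\eta$ on~$B_j$. Consider a plane in these directions
and two bad parameter values in it, at small distance $\delta$, with curves
$\gamma$ and~$\gamma'$. Put $w=\gamma'-\gamma$ and suppose that
$|\oint w\,\dd\theta|\le\eta\delta$. Let $\Phi$ be a periodic primitive of $w$
minus its mean. Comparing generating functions gives
\begin{align*}
 \Phi(f\theta)-\Phi(\theta)&=C_1+O(\eta\delta+w(\theta)^2),\\
 \Phi(\sigma\theta)-\Phi(\theta)&=C_2+\delta P(\sigma\theta)
   +O(\eta\delta+w(\theta)^2).
\end{align*}
Here $f$ and $\sigma$ act on $\gamma$, the function $P$ is a unit linear
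combination of $P_1$ and $P_2$, and the implied constants do not depend
on~$\eta$.

At a maximum and at a minimum of $\Phi$ we have $w=O(\eta\delta)$. Evaluating
there shows $C_1=O(\eta\delta)$. Along the next $n$ iterates of these two points
we still have $w=O(\eta\delta)$, and $\Phi$ stays within $O(\eta\delta)$ of its
extreme value. If $\sigma\theta\in B_j$ is such an iterate, then
$w(\theta)=O(\delta)$. The left hand side of the second formula is then at least
$-O(\eta\delta)$ for the maximum and at most $O(\eta\delta)$ for the minimum. So
$P$ has the same value, up to $O(\eta)$, on all three discs. This is absurd for
small~$\eta$.

Therefore $|\oint w\,\dd\theta|>\eta\delta$. Locally, a bad parameter value is a
Lipschitz function of the area under its curve. The bad values thus form a null
set in the plane.
\end{proof}

\noindent
From now on $\xi$ satisfies lemma~\ref{generic}.

\subsection{Crossing invariant tori}\label{crossing}

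\noindent
Fix an open invariant subset $\cO$ of the zero level. Let $\cV$ consist of the
points $x$ of cylinders such that every compact arc of $W^u(x)$ is a uniform
limit of arcs in~$\cO$. This set is invariant, closed in each cylinder and
contained in $\overline\cO$. It does not depend on the choice of time.

If $W^s(x')$ meets $\cO$, then $x'\in\cV$. Indeed, the hypothesis is open in
$x'$ and recurrent points are dense. For a recurrent $x'$, the images of a small
arc in $\cO$ transverse to the stable manifold accumulate on $W^u(x')$. We
conclude:
\begin{equation}\label{jump}
\parbox{0.85\textwidth}{\emph{if $x\in\cV$ and a short arc of $W^u(x)$ has its
ends on opposite sides of $W^s(M')$, then it meets the stable leaf of a point of
$\cV\cap M'$.}}
\end{equation}

Let $\gamma\subset M$ and $\gamma'\subset M'$ be interior tori. Consider a
section of the flow with canonical co-ordinates
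$(\theta,t;J,e)\in\T^2\times\R^2$, in which $W^s(M')$ is a hypersurface
$e=-H^s(\theta,J,t)$ and $W^s(\gamma')$ is the graph of a closed Lipschitz
form~$\zeta$. A \emph{connection} from $\gamma$ to $\gamma'$ is a $C^{1,1}$
function $\Delta$ on an open subset of $\R^2$ such that
\begin{itemize}
\item the graph of $\zeta+\dd\Delta$ lies in $W^u(\gamma)$, and
\item the set where $\Delta$ is maximal, or the set where it is minimal, is
non-empty and closed in~$\R^2$. We call it the extremal set.
\end{itemize}
The connection is \emph{periodic} if $\Delta$ descends to an open subset
of~$\T^2$.

\begin{lemma}\label{degree}
Let $\gamma\subset\cV$, and let the extremal set of a connection to $\gamma'$
have a compact component. Then $\cV$ contains a continuum in $M'$ that meets
$\gamma'$ and has points above it. The same holds with points below it.
\end{lemma}

\begin{proof}
Let $g$ be the value of $e+H^s$ on the graph of $\zeta+\dd\Delta$, and put
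$b=\partial_\theta\Delta$. The mapping $(g,b)$ vanishes exactly where
$\dd\Delta=0$, and is homotopic to $(\partial_t\Delta,\partial_\theta\Delta)$
through such mappings. A point with $g=0$ lies in $W^s(M')$, and the sign of $b$
tells on which side of $\gamma'$ its base point lies. Let $Z'$ be the set of
points near which $g$ takes both signs. By lemma~\ref{generic}(i) and
connectedness, $g$ then changes sign along unstable leaves arbitrarily close by.
So by~\eqref{jump} the base points of $Z'$ belong to~$\cV$.

Fill the holes of the compact component, making $\Delta$ constant on them. The
filled component has a disc neighbourhood in the enlarged domain. Sard's theorem
holds for $C^{1,1}$ functions of two variables~\cite{Bat}. So a regular level
close to the extreme one contains a circle $C$ around the component, bounding a
disc $D$ in this neighbourhood. On $C$ the mapping $(g,b)$ has degree~$\pm1$.

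Put $Z=D\cap(Z'\cup\{\dd\Delta=0\})$. Off $Z$ the function $g$ has a locally
constant weak sign $\varsigma$. Suppose that no continuum in $Z$ joins
$C\cap\{b>0\}$ to $\{b\le0\}$. Then $Z$ splits into compact sets
$Z_+\supset Z\cap C\cap\{b>0\}$ and $Z_-\supset Z\cap\{b\le0\}$. Let $\tilde b$
be continuous and equal to $\pm1$ on~$Z_\pm$. The mapping
$(\varsigma\operatorname{dist}(\cdot,Z),\tilde b)$ has no zero in $D$, and on
$C$ it is linearly homotopic to $(g,b)$. This contradicts the degree.

So such a continuum exists. It has a subcontinuum in the closure of
$Z'\cap\{b>0\}$ that meets both $b>0$ and $b=0$. Project this subcontinuum
to~$M'$. The case $b<0$ is the same.
\end{proof}

\begin{lemma}\label{compact}
For a periodic connection from a torus to itself, all components of the extremal
set are compact.
\end{lemma}

\begin{proof}
Suppose that a component is unbounded. Its points are homoclinic to~$\gamma$.
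Project it along the lifted inner orbits of its stable base points to the lifted
curve $t=0$. If the interior of this projection misses the minimal set, then the
component lies on one orbit or in the strip over a gap. The width of such a strip
tends to zero at infinity. The extremal set is closed and periodic, so it
contains an orbit segment. This contradicts lemma~\ref{generic}(i).

Hence some compact subcontinuum $K$ projects onto an interval whose interior
meets the minimal set. A minimal orbit returns to this interval infinitely
often. By lemma~\ref{generic}(ii) there is a return $x$ over which all points of
$K$ are transverse. Over a small interval around $x$, the set $K$ lies in
finitely many branches of scattering mappings. Each of its components there
reaches an end of the small interval. So finitely many arcs of these branches
cover the interval, and the interior of one of them meets the minimal set, which
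is perfect. This contradicts lemma~\ref{generic}(iv).
\end{proof}

\noindent
A cylinder is \emph{passable} if it has twist and each interior torus has a
periodic connection to itself. It is \emph{reached} if $\cV$ contains all its
interior minimal tori.

\begin{proposition}\label{propagation}
Let $M$ be passable. If the section $t=0$ of $\cV$ contains an invariant
continuum that separates the two ends of $M$, then $M$ is reached. In
particular, this is so if $\cV$ meets an interior minimal torus.
\end{proposition}

\begin{proof}
Let $\cV_0$ be the component of the section of $\cV$ that contains the
continuum. A minimal torus that meets $\cV_0$ is contained in it. Suppose that
one is disjoint from $\cV_0$, say above it. By Birkhoff's theorem the region
between them is bounded below by a torus $\gamma\subset\cV_0$.
Lemmas~\ref{degree} and~\ref{compact} show that $\cV_0$ has points in this
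region, a contradiction.
\end{proof}

\subsection{Simple resonances}\label{simple}

\noindent
Passable cylinders arise from Hamiltonians of the form
\begin{equation}\label{model}
 \cH=\nu_0J+\lambda\bigl(\cH_0(y,\psi,J)+R(y,\psi,J,\theta,t)\bigr),
 \qquad 0<|\lambda|\le1 .
\end{equation}
The norms in the next statement are $C^k$ norms for a large fixed~$k$.

\begin{proposition}\label{cylinder}
There is $N$ with the following property for all large~$\Lambda$. Let
$\|\cH_0\|\le\Lambda$ and $\|R\|\le\Lambda^{-N}$. For $J$ in an interval of
length at least $1/\Lambda$ let $\cH_0$ have a saddle, with Hessian determinant
at most $-1/\Lambda$ and value $\alpha(J)$, where $|\alpha''|\ge1/\Lambda$. Let
it have a homoclinic loop of length at most $\Lambda$, on which
$\Lambda|\nabla_{y,\psi}\cH_0|$ is at least the distance to the saddle. Then
these saddles continue to a passable cylinder, covering the interval up to a
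distance $\Lambda^{-2}$ from its ends.
\end{proposition}

\begin{proof}
Move the saddles to the origin, diagonalize them and dilate $(y,\psi)$ and $J$
by suitable powers of~$\Lambda$. Take an iterate of the period mapping that
covers a characteristic time of the saddle. Whatever $\nu_0$ and $\lambda$ are,
it is close to the product of a linear saddle and a rotation. So the manifold
and its local leaves persist, with errors $\Lambda^{C-N}$. The inner iterate is
$\Lambda^{C-N}$--close to an integrable mapping with twist at least
$\Lambda^{-C}$. Hence there are minimal tori, two of which we take as boundary,
and all tori have slope at most $\Lambda^{C-N/2}$.

Outside a $\Lambda^{-C}$--neighbourhood of the saddle, time and $\cH_0$ are
co-ordinates along the loop, with bounds polynomial in~$\Lambda$. The leaves can
therefore be continued to a section transverse to the loop, again with errors
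$\Lambda^{C-N}$. There $W^u(\gamma)$ and $W^s(\gamma)$ are graphs of closed
Lipschitz forms over $(\theta,t)$. By Stokes' theorem both forms have the same
periods. A primitive of their difference is a periodic connection.
\end{proof}

\begin{remark}\label{flexible}
The proof uses only a family of hyperbolic tori with twist whose stable and
unstable manifolds cut a section in graphs, with all bounds polynomial
in~$\Lambda$. In section~\ref{separatrix} we apply it in this form.
\end{remark}

\noindent
Now take an edge of the path, with vector $k$ and $n=|k|$. Remove the
$\rho$--neighbourhood of each end point at which $k$ is not dominant. Let
$\mathcal N$ consist of the $k'\notin\Z k$ with $|k'|<(1+\varepsilon)n$. Each
$k'\cdot(\Omega,1)$ is affine on the edge and has no zero where $k$ is dominant.
At the end points it is rational with polynomial denominator. So
lemma~\ref{averaging} applies with $\varrho=\rho^2$ and $N=n^2$, and gives
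\[
 H=h(I)+f_{*0}(I)+\operatorname{Re}\bigl(G(I)\,\ee^{\ii k\cdot\vartheta}\bigr)
   +O\bigl(r^{(1/2-o(1))(1+\varepsilon)n}\bigr).
\]
By \eqref{upper}, \eqref{derivative} and lemma~\ref{lower} we have
$|G|=r^{(1/2+o(1))n}$ along the resonance curve of $h+f_{*0}$, outside a rare
event. (Varying $\xi_k$ moves this curve by at most $r^{n/3}$, which does not
affect the hypotheses of the lemma.)

Reduce to the zero level and rescale the actions by $|G|^{1/2}$ about a point of
the curve. This gives~\eqref{model} with $R=O(r^{\varepsilon n/4})$, where
$\cH_0$ is a quadratic form in $(y,J)$ plus a multiple of $\cos(\psi-\psi_0)$.
By lemma~\ref{twist} the hypotheses of proposition~\ref{cylinder} hold with
polynomial~$\Lambda$. We call such co-ordinates a \emph{pendulum chart} for~$k$.

The cylinders of two pendulum charts for $k$ agree where the charts overlap,
even if they come from different normal forms. Indeed, in both charts
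$\psi=k\cdot\vartheta+o(1)$. A torus of the first cylinder has
$\psi=\mathrm{const}+o(1)$ for all times, so in the second chart it lies near the
saddle or near the centre. Along its unstable leaves $\psi$ moves away
monotonically, up to $o(1)$. This is impossible near the centre, where $\psi$
oscillates. By proposition~\ref{propagation} we obtain the following.

\begin{proposition}\label{edge}
Outside a rare event, if one cylinder along an edge is reached, then all of them
are.
\end{proposition}

\section{Double resonances}\label{Double}

\noindent
Let an edge with vector $k_2$ end at a point $\Omega_*$ where another vector
$k_1$ is dominant. (In this section the indices label vectors.) Then $(k_1,k_2)$
is a basis of $\cL_{\Omega_*}$. Put $n_1=|k_1|$, let $n_2$ be the least norm in
$\cL_{\Omega_*}\setminus\Z k_1$, and set
\[
 \beta=r^{(n_2-n_1)/2}.
\]
Since $n_2-n_1\ge\varepsilon n_2/2$, both $r^{o(n_2)}$ and all polynomial
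factors are $\beta^{o(1)}$. Rounding coefficients shows that the norm $n_2$ is
attained in $k_2+\Z k_1$, and that vectors in $jk_2+\Z k_1$ with $|j|\ge2$ have
norm at least $2n_2-n_1$.

\subsection{The slow system}

\noindent
On the ball of radius $\rho^{1/2}$ about the double resonance apply
lemma~\ref{averaging} to all $k\notin\cL_{\Omega_*}$ with $|k|\le\rho^{-1/3}$,
taking $N=\rho^{-1/3}$. What remains outside $\cL_{\Omega_*}$ is negligible.
Reduce to the zero level with the angles $q=k_1\cdot\vartheta$,
$\varphi=k_2\cdot\vartheta$ and a third angle~$t$. Up to the negligible
remainder we obtain an autonomous system in two degrees of freedom.

Outside a rare event the harmonic $k_1$ has amplitude $A=r^{(1/2+o(1))n_1}$.
Shift $q$, rescale the actions by a multiple of $\sqrt A$ about the critical
point of the integrable part, and rescale time (possibly reversing it, which is
harmless since we treat both directions). The \emph{slow system} becomes
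$\cS=\cS_0+\cS_1$, where $\cS_0$ does not depend on $\varphi$ and
$\cS_1=O(\beta^{1-o(1)})$. For bounded rescaled actions,
\begin{equation}\label{slow}
 \cS_0=\tfrac12p^2+\cos q-1+\tfrac12bY^2+O(A^{1/3}).
\end{equation}
Here $Y$ is conjugate to $\varphi$ and $p-aY$ is conjugate to~$q$. In terms of
$Q_{ij}=D^2h(k_i,k_j)$ we have $a=Q_{12}/Q_{11}$ and
$b=(Q_{11}Q_{22}-Q_{12}^2)/Q_{11}^2$. For large actions the error
in~\eqref{slow} is small relative to $p^2+Y^2$. Lemma~\ref{twist}, applied also
to $k_2-jk_1$, gives
\begin{equation}\label{ab}
 |a|,\ |b|,\ \operatorname{dist}(a,\Z)\;=\;r^{o(1)} .
\end{equation}
The harmonics $\ee^{\ii j\varphi}$ of $\cS_1$ with $|j|\ge2$ contribute
$O(\beta^{3/2})$.

Equation~\eqref{slow} defines a pendulum chart for $k_1$. We denote its passable
cylinder by~$M_*$. The aim of this section is the following result.

\begin{proposition}\label{junction}
Outside a rare event, $M_*$ is reached if and only if the cylinders along the
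edge of $k_2$ are reached.
\end{proposition}

\noindent
Let $e_0(Y)$ be the value of $\cS_0$ at its saddle, and put $\nu=e_0'(Y)$ and
$E=\cS_0-e_0(Y)$. We follow the resonance $k_2$ through the rotations $E>0$ on
the side from which the edge arrives, say $p>0$. Fix constants
$0<c\ll c'\ll1$. We treat $E\le\beta^{c/2}$ and $E\ge\beta^c$ separately.

\subsection{Near the separatrix}\label{separatrix}

\noindent
For small $E$ the rotations of $\cS_0$ have period $T=(1+o(1))\log(1/E)$, with
$E\partial_ET=-1+o(1)$. During one period $\varphi$ advances by
\[
 \Theta=2\pi a+\nu T+O(A^{1/4}),
\]
and the error may be differentiated with respect to $\log E$ and~$Y$. The
resonance $k_2$ is given by $\Theta=0$. On it, $|\nu|=r^{1/3+o(1)}$ for
$\beta^2\le E\le\beta^{c/2}$. Thus $\varphi$ advances slowly even at the
separatrix.

Integrate $\{E,\cS_1\}$ along the separatrix orbit that has $\varphi=\psi$ at
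$q=\pi$. The result is
$\operatorname{Re}(G(Y)\ee^{\ii\psi})+O(\beta^{3/2})$. If $\cS_1$ is replaced by
$\ee^{\ii(\varphi+jq)}$ with $|j|\le r^{-o(1)}$, the integrand is a total
derivative up to an error $O(r^{1/4})$ after integration. The integral then has
modulus $|\ee^{2\pi\ii a}-1|+O(r^{1/4})$, which is $r^{o(1)}$ by~\eqref{ab}.
Apply \eqref{derivative} to a vector of norm $n_2$ in $k_2+\Z k_1$. The integral
magnifies its error term only by $r^{-o(1)}$, and varying this coefficient
changes $\cS_0$ only by $O(\beta^{1-o(1)})$. So lemma~\ref{lower}, applied to
$AG$, gives
\begin{equation}\label{melnikov}
 |G(Y)|=\beta^{1+o(1)}
\end{equation}
for all these $Y$, outside a rare event.

\begin{lemma}\label{inner}
The resonance $k_2$ carries passable cylinders from $E=\beta^{c/2}$ down to an
energy comparable to $|G/\nu|$. They are reached if and only if $M_*$ is.
\end{lemma}

\begin{proof}
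Fix a level of $\cS$ and let $E_0$ be the resonant value of $E$ on it. Put
$\kappa=|G|/(|\nu|E_0)$ and decrease $E_0$ until $\kappa$ first equals~$10$.
Record $E$ at the top of each rotation and the phase $\psi$ at the following
passage through $q=\pi$.

Let $\tau$ be the time measured from this passage. A rotation stays within
$O(\sqrt E)$ of the separatrix. Along it
$\{E,\cS_1\}=O(\beta^{1-o(1)}(\ee^{-|\tau|}+\sqrt E))$, and the gradient of
$\tau$ is $O(E^{-1/2})$. On the level, $Y$ varies by $O((E+\beta^{1-o(1)})/|\nu|)$.
Use variation of constants and~\eqref{melnikov}, and choose the origin and
orientation of $\psi$ suitably. The return mapping becomes
\begin{equation}\label{return}
\begin{aligned}
 E'&=E+|G|\,(\sin\psi+o(1)),\\
 \psi'&=\psi+|\nu|\,(1+o(1))\log(E'/E_0)+O(\beta^{1-o(1)}E^{-1/2}).
\end{aligned}
\end{equation}
This holds for $E,E'\in[\,|G|/100,\,20E_0]$, in $C^1$ with respect to $\psi$
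and $\log E$. The last error is much smaller than $|\nu|\sqrt\kappa$ when $E$ is
comparable to~$E_0$. So in the variables $\psi$ and $(E/E_0-1)/\sqrt\kappa$ the
mapping is, up to a relative $C^1$ error $o(1)$, a step of length
$|\nu|\sqrt\kappa\to0$ of the flow
\[
 \dot x=\kappa\sin\psi,\qquad\dot\psi=\log x,\qquad x=E/E_0,
\]
with time rescaled by~$\sqrt\kappa$. These rescaled flows form a compact family
for $0\le\kappa\le10$. They have a saddle at $(\psi,x)=(0,1)$ with separatrices
\begin{equation}\label{loops}
 x\log x-x+1=\kappa(1-\cos\psi).
\end{equation}

Hence the slow system has a hyperbolic periodic orbit on each level. Its period
satisfies $\nu T\approx-2\pi a$, so the derivative of $T$ with respect to the
energy is $-(1+o(1))\,bT/\nu^2$. This is the twist. The upper branches of its
invariant manifolds are $C^1$--close to the upper loop of~\eqref{loops}. Take
the strip between the line $\psi=\pi$ and its image, and glue its sides by the
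return mapping. This annulus is a section of the level. Both branches cut it in
circles transverse to a nearly vertical foliation. Choose Darboux co-ordinates
adapted to this foliation and add the energy and a conjugate time. Then both
manifolds are graphs. All bounds are moderate and the remainder is negligible,
so remark~\ref{flexible} gives passable cylinders.

Now let $9\le\kappa\le10$. The lower unstable branch of~\eqref{loops} tends to
$x=0$ at $\cos\psi=1-1/\kappa$. Follow the true branch to a small fixed
value~$x_1$. From there on each step lowers $E$ by at least $|G|/3$, as long as
$-0.6\le\psi\le-0.4$. The total further change of $\psi$ is
$O(x_1\log(1/x_1))+o(1)$, so $\psi$ stays in this range. The derivative
of~\eqref{return} has positive entries there, so the branch remains a monotone
graph down to $E=|G|/10$. On it $E+|G|\sin\psi$ changes sign with non-zero
derivative.

Stop the next passage at $\ee^{-\tau}=\beta^{1/4}$. The first line
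of~\eqref{return} remains valid up to that time for either sign of~$E'$. The
stable manifold of $M_*$ is given there by $E=O(\beta^{6/5})$, in~$C^1$. So the
branch crosses it transversely, with moderate bounds. In the same way the lower
stable branch crosses $W^u(M_*)$.

These intersections persist under the negligible remainder. For a minimal torus
$\gamma\subset\cV$ of either cylinder they give, by~\eqref{jump}, a closed curve
in $\cV$ on the other cylinder. This curve is close to a circle along which only
$t$ varies. The inner flow moves the other angle with non-zero speed. So the
orbits through the curve meet $t=0$ in a connected invariant set that winds
infinitely often around the cylinder. Its closure separates the ends, and
proposition~\ref{propagation} applies.
\end{proof}

\subsection{Bifurcation diagram}\label{diagram}

\noindent
We turn to the range from $E=\beta^c$ up to the distance $\rho^{2/3}$ from the
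double resonance. It overlaps both the range of lemma~\ref{inner} and the
pendulum charts of the edge. Let $(y,J)$ be the actions of $\cS_0$ and
$(\psi,\theta)$ the angles, homotopic to $(\varphi,q)$. Write $\cS_0=h_0(y,J)$.

The period is $O(\log(1/\beta))$. By Gronwall's inequality these co-ordinates
therefore have analytic widths at least $\beta^{Cc}$, and the second derivatives
of $h_0$ are at most $\beta^{-Cc}$. The resonance $\partial_yh_0=0$ is a graph
over~$E$, because $b\ne0$. For $E\le\beta^{c/2}$ the term of order
$a^2/(ET^3)$ dominates $\partial_y^2h_0$. For $E\ge1/r$ we have
$\partial_y^2h_0=(1+o(1))Q_{22}/Q_{11}$. So near both ends
$|\partial_y^2h_0|\ge r^{o(1)}$. In between it may vanish.

In the tube $|\partial_yh_0|\le\beta^{c'}$ we average over $\theta$ by
lemma~\ref{averaging}, with cut-off and number of steps $\beta^{-c'/2}$. The
system takes the form~\eqref{model}, with $R$ negligible and
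\[
 \cH_0=h_0(y,J)+W(y,\psi,J),\qquad \|W\|_{C^{10}}\le\beta^{0.9}.
\]
All higher derivatives are moderate. We regard $\cH_0$ as a family of
Hamiltonians in one degree of freedom with parameter~$J$. On a component of a
level set $h_0$ varies by at most $2\beta^{0.9}$. Hence the components through
critical points stay in $|\partial_yh_0|\le\beta^{0.4}$. They have polynomial
diameter, and diameter at most $\beta^{0.4}$ near the ends of the tube.

The first harmonic of $W$ may vanish somewhere, so we need a description of the
whole family. Write $\alpha(J)$ for the value of $\cH_0$ along a branch of
saddles.

\begin{lemma}\label{family}
Outside a rare event the normal form can be chosen such that the following hold
with moderate bounds.
\begin{itemize}
\item[(a)] The critical points are non-degenerate, except at transversely
unfolded centre-saddle bifurcations.
\item[(b)] The zeros of $\alpha''$ are simple.
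\item[(c)] A component of a level set contains at most two critical points. If
it contains two, then they are saddles with $\alpha_1'\ne\alpha_2'$ and
$\alpha_1'',\alpha_2''\ne0$.
\end{itemize}
\end{lemma}

\noindent
The phrase `with moderate bounds' means the following. For some moderate
$\Lambda$, the jets at one point, or at two or three points within polynomial
distance of each other and separated as in the proof, stay at distance
$1/\Lambda$ from the semi-algebraic sets that describe failure.

\begin{proof}
We use a simple principle. Suppose that a mapping from a box of coefficients to
$\R^j$ has moderate $C^2$ norm, and that its derivative has a moderate right
inverse everywhere. If the sides of the box have moderate inverses, then the
image measure has moderate density. To see this, subdivide the box and use $j$
co-ordinates with a large minor. Now apply the principle to jets at the points
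of a fine net. A semi-algebraic set whose co-dimension exceeds the number of
variables is then avoided by a distance $1/\Lambda$, outside a rare event.

Fix the coefficients of degree above $r^{-C}$ and divide the range of the others
into small boxes. In each box choose a base point at which the lower bound on
$A$ holds; boxes without one form a rare event. Use the co-ordinates of the base
point, and include the variation of $H$ over the box in $\cS_1$ before averaging
over~$\theta$. Then $\cH_0$ depends holomorphically on the coefficients, with
moderate bounds.

It remains to realize arbitrary jets. Consider perturbations of $\cS$ of the
form
\[
 F=\ee^{\ii j\varphi}\,g(q)\,u(Y,\cS_0),
\]
where $j$ and the degree of the polynomial $u$ are bounded and $g$ is a
trigonometric polynomial. The average of $F$ over $\theta$ is
$\ee^{\ii j\psi}c_j(y,J)\,u(Y,h_0)$. Near $q=\pi$ the density of the time
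average, its inverse and the derivative of the phase are polynomial. So a $g$ of
polynomial degree peaked at $q=\pi$ gives $|c_j|\ge\beta^{o(1)}$ at any three
given points. Moreover $(Y,h_0)$ are co-ordinates in the action plane.

By Hermite interpolation, given a function $W'$ and three points within
polynomial distance, there is a combination $F$ whose average has the same jets
as $W'$ at these points. Using divided differences, its analytic norm near the
three tori is at most $\beta^{-Cc}\|W'\|_{C^{10}}$, uniformly in the points. By
lemma~\ref{averaging} the derivative of $\cH_0$ in the direction $F$ differs
from this average by at most $\beta^{1/2}\|W'\|_{C^{10}}$ in~$C^{10}$. Iterating
on the error gives a right inverse. For prescribed jets its norm is polynomial
in $1/\beta$ and in the inverse separation of the points.

Each such $F$ is holomorphic and moderate on the ball of radius $\rho^{1/2}$.
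Multiply it by $\partial_eH$, return to the original variables and truncate the
Fourier and Taylor series. On the ball of radius $\rho^{0.6}$ this approximates
$F$, to any given precision $1/\Lambda$, by a polynomial in $z,\bar z$ of order
at least $n_0$, of degree $r^{-C}$ and with moderate coefficients. So the
principle applies.

The failure of (a) or (b) has co-dimension at least four in three variables.
Once (a) holds, distinct critical points are at distance at least $1/\Lambda$,
unless they are near one centre-saddle bifurcation. For separated points the
failure of (c) imposes six conditions on five variables, or eight on seven.
\end{proof}

\noindent
Call $J$ a \emph{Maxwell value} if two saddles lie on one component of a level
set. For other values the component of a saddle is a figure eight. Call the
saddle \emph{essential} if both loops wind around the $\psi$--circle. Saddles
near a centre-saddle bifurcation have a small loop and are not essential. So
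essential saddles are non-degenerate with moderate bounds.

\begin{lemma}\label{chain}
The two ends of the tube are joined by a finite chain of branches of essential
saddles, in which consecutive branches meet at a Maxwell value, on the same
component of a level set.
\end{lemma}

\begin{proof}
Near each end $\cH_0$ is strictly convex or concave in $y$. So there is exactly
one essential saddle there for a generic value of~$J$. A branch of essential
saddles can end only at a Maxwell value.

The regular level curves that wind around the $\psi$--circle are ordered by
height and oriented by the flow. Their orientation reverses exactly when an
essential saddle is passed. At a Maxwell value whose component winds around the
circle, take two such curves just above and below it. They persist, so the number
of essential saddles between them has the same parity on both sides of the
Maxwell value. If the component does not wind around, there are none.

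Thus the branches form a finite graph in which all vertices have even degree,
except the two ends, which have degree one. These two lie in the same component.
\end{proof}

\noindent
Away from Maxwell values and zeros of $\alpha''$, proposition~\ref{cylinder}
turns the chain into passable cylinders.

\begin{lemma}\label{ends}
At the two ends of the tube these cylinders coincide with those of
lemma~\ref{inner} and with those along the edge.
\end{lemma}

\begin{proof}
Take a minimal torus of one of the latter cylinders, over a value of $J$ away
from the exceptional ones. On it $\psi$ varies by $o(1)$ for all times, so it
lies in the tube. Let $x$ be one of its points. For any moderate $\Lambda$, the
two branches of $W^u(x)$ contain points within $1/\Lambda$ of $x$ whose orbits
together sweep more than a full turn of $\psi$ in moderate time. During such a
time $J$ and $\cH_0$ are constant up to negligible errors.

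Say that $\cH_0$ is convex in~$y$. Below the level of the essential saddle no
level curve sweeps a full turn. So, up to an error $1/\Lambda$ that we can make
as small as we wish, $x$ is not below that level. If $x$ were not close to the
essential saddle, its own orbit would then make almost a full turn in moderate
time. Hence the torus stays close to the saddles and lies in their cylinder.
\end{proof}

\subsection{Passage through the bifurcations}

\noindent
It remains to pass the zeros of $\alpha''$ and the Maxwell values. From now on
$\Lambda$ denotes moderate constants and $\delta$ a negligible bound for~$R$. We
need two further results from {\sc kam}~theory. In both, the constants depend
polynomially on the bounds and on the Diophantine constant, which we take to be
of the form $1/\Lambda$.

\begin{itemize}
\item[(K1)] Let an inner Hamiltonian be negligibly close to $\alpha(J)$ in a
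high norm. There are an exact change of variables and a function $\tilde\alpha$,
negligibly close to the identity and to~$\alpha$, with the following property.
The new Hamiltonian minus $\tilde\alpha(J)$ vanishes to a prescribed finite order
at every $J$ where $\tilde\alpha'(J)$ is Diophantine. Both depend smoothly on
parameters. No twist is needed. This is the translated torus theorem of
R\"ussmann and Herman with Whitney smooth dependence~\cite{BHS,Wag}; the change
of variables straightens the Whitney extended family of tori.
\item[(K2)] If moreover the twist is at least $1/\Lambda$, then such a
Diophantine torus of our analytic system and its local whiskers are analytic,
with width $1/\Lambda$, see~\cite{FLS}.
\end{itemize}

\noindent
We normalize $J$ and $-\tilde\alpha(J)$ to be the periods of the action form on
these tori. The \emph{special values} are the solutions of $\tilde\alpha''=0$
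and, near Maxwell values, of $\tilde\alpha_1=\tilde\alpha_2$.

At a Maxwell value the component of the level set is a graph with two vertices
and four oriented edges, which we call \emph{arcs}. Suppose that both special
tori are Diophantine. Along an arc between the two saddles, the unstable manifold
of one special torus and the stable manifold of the other cut a section in graphs
with equal periods. Their difference is $\dd\Delta$ for a function $\Delta$ on
$\T^2$ of negligible size. Put
\[
 \varrho(\Delta)=\sup_{U,\pm}
 \frac{\max_{\overline U}(\pm\Delta)-\max_{\partial U}(\pm\Delta)}
      {\operatorname{diam}U},
\]
where $U$ runs through the bounded open subsets of~$\R^2$.

\begin{lemma}\label{special}
Outside a rare event all special tori are Diophantine, and
$\varrho(\Delta)\ge\ee^{-\Lambda}$ for all arcs between two saddles.
\end{lemma}

\begin{proof}
There are moderately many special values, and on small boxes of coefficients
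they depend smoothly on~$\xi$. The jets realized in the proof of
lemma~\ref{family} allow us to move each special frequency with speed at least
$1/\Lambda$. The principle stated there gives the first claim.

For the second claim use the Whitney extended tori. Their leaves cut the section
in two graphs whose difference $X_\xi$ is smooth in $\xi$ and equals $\dd\Delta$
when the tori are invariant. A perturbation supported in a flow box on the arc
adds the gradient of its time integral to $X_\xi$, up to negligible terms. So it
realizes any value of $X_\xi$ and of the symmetric part of $DX_\xi$ at a point.
By Jackson's theorem such perturbations are approximated to precision
$1/\Lambda$ by polynomials of moderate degree, with coefficients at most
$\ee^{\Lambda}$.

Now apply the principle on boxes of side $\ee^{-\Lambda}$, with $\ee^{\Lambda}$
in place of the moderate bounds. On these boxes the variation of $H$ is
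negligible. The vanishing of $X_\xi$ and of the determinant of the symmetric part
are three conditions on two variables. So $\Delta$ has a maximum whose Hessian is
bounded away from degeneracy by $\ee^{-\Lambda}$, and a small disc about it gives
the claim.
\end{proof}

\noindent
Shift the special value to $J=0$. For a torus let $\mu$ be its period along the
$\theta$--circle. Proposition~\ref{cylinder}, with $\Lambda/|\mu|$ in place of
$\Lambda$, applies for $|\mu|\ge\delta^{1/2N}$. So only negligible $\mu$ remain.

\begin{lemma}\label{twistless}
If the cylinder on one side of a zero of $\alpha''$ is reached, then so is the
cylinder on the other side.
\end{lemma}

\begin{proof}
At distance $|\mu|$ from the special torus the twist is at least
$|\mu|/\Lambda$, while by (K1) the non-integrable part is $O(|\mu|^k)$ with $k$
large. So minimal tori accumulate on the special torus from both sides. The
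cylinders between them have twist, and their tori have negligible slope. The
homoclinic loop is regular, so all these tori, and the special one, have periodic
connections as in proposition~\ref{cylinder}.

Hence $\cV$ contains minimal tori converging to the special torus, and therefore
the special torus itself. By lemmas~\ref{degree} and~\ref{compact} it contains a
continuum reaching to the other side. This continuum meets minimal tori there.
\end{proof}

\begin{lemma}\label{maxwell}
Let $M_1,M_2$ be the cylinders of the two saddles at a Maxwell value. If one of
them is reached on one side of this value, then both are reached on both sides.
\end{lemma}

\begin{proof}
Let $\varrho$ be the least of the numbers $\varrho(\Delta)$ over the arcs
between the two saddles. There are such arcs in both directions. For tori of
$M_1$ and $M_2$ with periods $\mu,\mu'$, the difference of the two graphs on a
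section is $\dd\Delta+O(\Lambda(|\mu|+|\mu'|))$. Choose a moderate $\Lambda_1$
such that this error is less than $\varrho/4$ for
$|\mu|,|\mu'|\le2\varrho/\Lambda_1$. On a set $U$ that nearly realizes
$\varrho(\Delta)$ we then have a connection with compact extremal set. By
lemma~\ref{degree}, if $\cV$ contains one minimal torus in this range, then it
contains all minimal tori of both cylinders in this range. By (K1) there are
minimal tori with $\varrho/\Lambda_1<\pm\mu<2\varrho/\Lambda_1$.

It therefore suffices to show that both cylinders are passable for
$|\mu|\ge\varrho/\Lambda_1$. If each saddle has a homoclinic loop, this is
proposition~\ref{cylinder}. Otherwise all four arcs are heteroclinic, two in
each direction. We must then find a periodic connection from a torus
$\gamma\subset M_1$ to itself that passes near~$M_2$; the other case is
symmetric. Let $\nu_1,\nu_2$ be the special frequencies.

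\paragraph{The nearly extremal set.}
Let $\Delta$ belong to the arc that realizes $\varrho$. We claim that there is a
moderate $\ell$ such that every curve negligibly close to a segment of slope
$\nu_2$ and length $\ell$ contains a point where
\begin{equation}\label{deficiency}
 \Delta\ge\max\Delta-\ell\varrho ,
\end{equation}
and likewise for the minimum.

By (K2), $\Delta$ is analytic with width $1/\Lambda$ in an analytic section, and
$\osc\Delta\ge\ee^{-\Lambda}$. Truncating its Fourier series at a moderate order
and using Bernstein's inequality gives $|\dd\Delta|\le\Lambda\osc\Delta$. A
change of section reparametrizes $\Delta$ with moderate bounds and adds
$O(\Lambda|\dd\Delta|^2)$. This is harmless, because $|\dd\Delta|^2$ is a
negligible multiple of $\max\Delta-\Delta$.

So $\Delta$ is below its middle value on discs of radius
$\varsigma=1/\Lambda$ about its minima. Choose a moderate $\ell'$ such that
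segments of slope $\nu_2$ and length $\ell'$ are $\varsigma/8$--dense in~$\T^2$.
By the definition of $\varrho$, the set
$\{\Delta\ge\max\Delta-\Lambda\ell'\varrho\}$ contains a continuum in $\R^2$ of
diameter $3\ell'$. If $\osc\Delta\le2\Lambda\ell'\varrho$, the claim is trivial.
Otherwise the continuum avoids the discs, so it has width at least $\varsigma/2$
across the direction~$\nu_2$. Every curve close to a segment of length $10\ell'$
then crosses one of its translates. This proves~\eqref{deficiency}. We enlarge
$\ell$ so that also $\ell\ge4\log(\Lambda_1/\varrho)$.

\paragraph{The passage near $M_2$.}
Straighten $W^{u,s}(M_2)$ by a canonical transformation, and rescale space and
time. The Hamiltonian becomes
\[
 H_2(\theta,J,t)+us\,G(u,s,\theta,J,t),\qquad H_2=\nu_2J+O(\Lambda J^2).
\]
Here $G$ is close to $1$, and the dependence on $\theta$ and $t$ is negligible.
The incoming arcs cross $s=\pm1$ and the outgoing ones cross $u=\pm1$. Write
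$x=(\theta,t)$. On these sections $W^u(\gamma)$ and $W^s(\gamma)$ are the graphs
of $\dd v^-$ and $\dd v^+$, where
\[
 v^-=\mu\theta-\bar\alpha t+\Delta_1+O(\Lambda|\mu|),\qquad
 v^+=\mu\theta-\bar\alpha t-\Delta_2+O(\Lambda|\mu|)
\]
in $C^{1,1}$, and $\bar\alpha=\nu_1\mu+O(\Lambda\mu^2)$. Up to sign, $\Delta_1$
and $\Delta_2$ are the functions of the incoming and the outgoing arc. One of the
two arcs is taken to be the one realizing~$\varrho$. The other one is still free.

Given $x_2=(\theta_2,t_2)$ and $t_1$ with $T=t_2-t_1\in[1,T_1]$, where $T_1$ is
moderate, solve the boundary value problem
\[
 s(t_1)=s_1,\quad J(t_1)=\partial_\theta v^-(x_1),\qquad
 u(t_2)=u_2,\quad\theta(t_2)=\theta_2 ,
\]
with $|s_1|\le1$, $u_2=\pm1$ and $x_1=(\theta(t_1),t_1)$. The hyperbolic
variables are determined by the usual contraction. The variables $\theta,J$ are
determined by a contraction as well, since $J$ and the Lipschitz constant of
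$\partial_\theta v^-$ are negligible. Put
\[
 \Psi(x_2,t_1)=v^-(x_1)+s_1u(t_1)
   +\int(J\,\dd\theta+s\,\dd u-\cH\,\dd t)-v^+(x_2).
\]
For $s_1=\pm1$ this is a $C^{1,1}$ function on $\T^2\times[1,T_1]$. By the first
variation formula, $\partial_{t_1}\Psi=0$ means that the orbit lies in
$W^u(\gamma)$. In that case $\dd v^++\partial_{x_2}\Psi$ is its momentum on the
outgoing section.

The same formula gives $\partial\Psi/\partial s_1=u(t_1)$. At $s_1=0$ the
variables $\theta,J$ follow the inner flow of $H_2$. That flow has action
$O(\Lambda TJ^2)$ and advances $\theta$ by $\nu_2T+O(\Lambda T|J|)$. Hence
\begin{equation}\label{action}
 \Psi=\Delta_1(x_1)+\Delta_2(x_2)+(\nu_1-\nu_2)\mu\,T+s_1u_2\,\mathcal C
   +O\bigl(\Lambda|\mu|+\Lambda T|\dd\Delta_1(x_1)|^2\bigr),
\end{equation}
where $x_1$ now refers to the inner orbit,
$\Lambda^{-1}\ee^{-2T}\le\mathcal C\le\Lambda\ee^{-T/2}$, and $\Lambda$ does not
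depend on~$T_1$.

Suppose that $(\nu_1-\nu_2)\mu<0$. Choose the free arc so that $s_1u_2=-1$. Put
$m=\max\Delta_1+\max\Delta_2$. The last error in~\eqref{action} is a negligible
multiple of $\max\Delta_1-\Delta_1(x_1)$. Therefore
\[
 \Psi\le-1/\Lambda\quad\text{at }T=1,\qquad
 \Psi\le m-|\mu|T_1/\Lambda+\Lambda|\mu|\quad\text{at }T=T_1 .
\]
Now fix the end point on the free arc at a maximum of its function, and let $T$
run through $[\ell,2\ell]$. The other end point follows a segment of slope
$\nu_2$, up to a negligible error. By~\eqref{deficiency} and
$\varrho\le\Lambda_1|\mu|$, at some $T$ we have $\Psi\ge m-\Lambda\ell|\mu|$.
For a large moderate $T_1$ the maximum of $\Psi$ is thus attained only in the
interior. If $(\nu_1-\nu_2)\mu>0$, take $s_1u_2=1$ and use minima.

\paragraph{Elimination of the transit time.}
We show that $\Psi$ is strictly concave in $t_1$ near each maximum. For this we
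need $\gamma$ to be very close to a smooth torus. Near the analytic special
torus of $M_1$, scale $J$ by $|\mu|$ and the hyperbolic variables by
$|\mu|^{1/2}$. The Hamiltonian becomes linear plus $O(\Lambda|\mu|^{1/2})$. The
divisors are Diophantine or have non-zero real part. For some $a_0>0$ we can
therefore perform $|\mu|^{-2a_0}$ averaging steps as in lemma~\ref{averaging},
compare~\cite{JV}. They leave a function of $J$ and of the product of the
hyperbolic variables, up to an error $\exp(-|\mu|^{-2a_0}/C)$. By the slope
estimate, $\gamma$ is within $\epsilon=\exp(-|\mu|^{-a_0})$ of a moderately
smooth torus in the Lipschitz norm.

Since $\mu$ is negligible, $\epsilon$ is smaller than any power of
$K=\ee^{-\Lambda T_1}$. The second derivatives of $\Psi$ exist almost everywhere
and differ at two points by at most $K^{-1}(\epsilon+\text{distance})$. On the
ball of radius $\epsilon$ about a maximum they are therefore within
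$\epsilon^{1/2}$ of one negative semi-definite matrix $B$ of norm at most
$K^{-1}$.

The end point of an orbit on the outgoing section determines $t_1$, with
Lipschitz constant at most~$K^{-1}$. So
$|\partial_{t_1}\partial_{x_2}\Psi|\ge K$. By semi-definiteness the
$(t_1,t_1)$ entry of $B$ is at most $-K^3/C$. Hence near each maximum
$\partial_{t_1}\Psi=0$ defines $t_1$ as a Lipschitz function of~$x_2$. Two maxima
with the same $x_2$ give the same point of $W^s(\gamma)$, hence the same orbit,
and coincide. So these local solutions fit together. Substituting them into
$\Psi$ gives a periodic connection from $\gamma$ to itself.
\end{proof}

\noindent
Lemmas~\ref{twistless} and~\ref{maxwell} and proposition~\ref{propagation} show
that if one cylinder in the chain of lemma~\ref{chain} is reached, then all are.
Together with lemmas~\ref{ends} and~\ref{inner} this proves
proposition~\ref{junction}.

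\section{Instability}\label{Instability}

\noindent
We now prove theorem~\ref{main}. There are $r^{-o(1)}$ edges and vertices at
scale $r$, and each gives rise to finitely many rare events. None of these events
depends on~$\cO$. The sum of their probabilities over dyadic $r$ converges. So,
almost surely, lemma~\ref{generic} holds and there is $r_0>0$ such that none of
the events occurs at the scales $r\le r_0$.

Let $U$ be a ball about the origin whose closure is disjoint from the cylinders
at scale~$r_0$. Suppose that all solutions on the zero level that start
sufficiently close to the origin remain in~$U$. Let $\cO$ be the interior, in the
punctured zero level, of the closure of the union of their forward orbits. By
Poincar\'e recurrence $\cO$ is invariant in both time directions. It contains all
points of the level close to the origin, hence a cylinder far along the path.
This cylinder is reached.

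Follow the path outwards. Proposition~\ref{edge} carries us along each edge. At
a vertex, the two adjacent edges are admissible and so have the same dominant
vector. If both lie on the dominant line, then their pendulum charts overlap. If
not, an edge on the dominant line shares its cylinder with $M_*$, and an edge on
another line is linked to $M_*$ in both directions by
proposition~\ref{junction}. After finitely many steps a cylinder at scale $r_0$
is reached. It therefore meets $\overline\cO\subset\overline U$, a contradiction.
\qed

\section{Conclusions}\label{Conclusions}

\noindent
In three degrees of freedom the sign of the quadratic part decides the stability
of almost every analytic elliptic equilibrium: definite ones are stable and
indefinite ones are not. The instability is invisible in every truncated normal
form. It coexists with invariant tori of almost full measure and with doubly
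exponential stability times. Since $n_0$ is arbitrary, it is produced by Taylor
coefficients of arbitrarily high order, which may be taken arbitrarily small.

Three questions are not answered here. We give no upper bound for the time of
escape. We say nothing about Baire generic Hamiltonians, whose resonant harmonics
need not obey the lower bounds of lemma~\ref{lower}. Finally, the proof is
confined to three degrees of freedom, because Birkhoff's theorem and the
construction of the path are both planar.

\appendix

\section{Proof of Proposition~\ref{path}}\label{appendix}

\noindent
Identify a resonant vector $k$ with its first two components $m\in\Z^2$. At
scale $r$ we have $|k|=(1+O(r))\|m\|$, where
\[
 \|m\|=|m_1|+|m_2|+|m\cdot\Omega_0| .
\]
So it suffices to obtain dominance in this norm with the factor $1+2\varepsilon$.
The unit ball $B$ is a hexagon. Call the directions of its vertices and of its
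sides \emph{special}. Put $\|m\|_v=\min_x\|m+xv\|$. If neither $m$ nor $v$ is
special, then $\|m\|_v<\|m\|$.

Two unit vectors $\hat m,\hat v$ are \emph{transverse} if
$\|\hat m\pm\hat v\|\ge1+\sigma$ for some $\sigma>0$. The triangle inequality
then gives
\begin{equation}\label{transverse}
 \|x\hat v+y\hat m\|\ge\min(|x|,|y|)+\sigma\max(|x|,|y|).
\end{equation}
If $\hat v$ is parallel to a side, then the midpoint of that side is transverse
to~$\hat v$, since sides have length less than~$2$. Otherwise the vertex at which
a line parallel to $\hat v$ supports $B$ is transverse to~$\hat v$. We call this
point the \emph{top} for~$\hat v$. It lies on a side whose linear form $\ell$,
equal to $1$ on the side, has $|\ell(\hat v)|<1$; otherwise $B$ would be a
parallelogram.

Let $\Omega_*$ be rational with denominator~$D$. Its resonance lattice
$\Gamma\subset\Z^2$ has successive minima $n_1\le n_2$, and $D$ is comparable to
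$n_1n_2$. The \emph{spokes} are the lines $v\cdot(\Omega-\Omega_*)=0$ with
$v\in\Gamma$ primitive. All other resonant lines have the form
$Dm\cdot(\Omega-\Omega_*)=j$ with an integer $j\ge1$. Those with $j=1$ are the
\emph{chords}; their $m$ fill a coset of~$\Gamma$. Two facts follow.
\begin{itemize}
\item At a rational point of a chord, the chord and the spoke through the point
form a basis of the resonance lattice.
\item If $\|m\|_v\ge(1+2\varepsilon)\|v\|$, then the spoke $v$ is dominant from
$\Omega_*$ (excluded) to the chord~$m$ (included).
\end{itemize}

A \emph{circuit} around $\Omega_*$ is a closed polygon that winds around it and
whose sides are admissible at all their points. If finitely many points of a path
are not admissible, and each is surrounded by a small circuit, then following the
circuits gives a nearby admissible path. We show that, for some fixed
$\varepsilon$, every $\Omega_*$ has a circuit of diameter $O(1/(Dn_2))$ whose
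lines have norm $O(n_2)$.

\subsection{Special case: a regular tie}

\noindent
Suppose that, after rescaling, $\Gamma$ has a basis of two transverse unit
vectors, neither of them special. By~\eqref{transverse} all other primitive
vectors are longer. Hence for each primitive $w$, the distance $g$ between the
lattice rows parallel to $w$ satisfies
\begin{equation}\label{rows}
 g<\|w\| .
\end{equation}
We say that a chord $m$ \emph{closes} the sector between two spokes $w,w'$ that
form a basis of $\Gamma$ if it crosses the sector and
\[
 \|m\|_w>\|w\|,\qquad\|m\|_{w'}>\|w'\|,\qquad\|m\|<\|v+im\|
\]
for all $i\in\Z$ and all $v=xw+yw'$ with integers $x,y\ge1$. The chord is then
dominant inside the sector, and the two spokes are dominant up to the chord. The
arguments below apply to every coset, so they cover both halves of each spoke.

\paragraph{Irrational directions.}
Such a direction lies in arbitrarily narrow sectors with
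$1\ll\|w\|\le\|w'\|$. Take $m$ at bounded distance from
$(\|w'\|+\frac12\|w\|)\hat m$, where $\hat m$ is the top for the direction. The
angle of the sector is $O(1/(\|w\|\|w'\|))$, so $\|m\|_w$ and $\|m\|_{w'}$ equal
$\|m\|+O(1)$. All the vectors $v$ have norm at least $\|w'\|+(1-o(1))\|w\|$.
By~\eqref{transverse}, $m$ closes the sector.

\paragraph{Rational directions.}
Let $w$ be primitive and $n=\|w\|$. Consider on one side of it the sectors
between $w$ and $w_j=w_0+jw$, for large~$j$. Let $\lambda$ be the linear form
with $|\lambda|=\|\cdot\|_w$ and $\lambda(w_0)=g$. Let $m_0$ be the vertex with
$\lambda(m_0)=1$ at which lines parallel to $w_j$ support~$B$. Put
$K=\|w_{j+1}\|=\|w_j\|+n$.

By~\eqref{rows} the group $g\Z+n\Z$ has an element in $(0,n/2]$. So for
infinitely many $j$ some row of the coset has $K-\lambda\in[n/2,\,n-\eta]$, with
$\eta>0$ fixed. Near the vertex $Km_0$ the hexagon $KB$ cuts this row in a
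segment longer than $n$, because $B$ is not a parallelogram. So the row contains
a chord $m$ with $\|m\|<K$ at bounded distance from~$Km_0$. If $w$ is parallel to
a side, choose $m$ in the cone over that side.

We have $\|m\|_w=\lambda(m)$ and $\|m\|_{w_j}=\lambda(m)+O(1/j)$, and both exceed
$\|w_j\|$. All the vectors $v$ have norm at least~$K$. If $w$ is not parallel to
a side, then \eqref{transverse} finishes the check. If it is, then
$\|v+m\|\ge\lambda(v)+\lambda(m)>\|m\|$. Also $\|v-m\|>\|m\|$, because
$\|m_0-w/n\|>1$. For $|i|\ge2$ use $\|m\|_v=(1+o(1))\|m\|$. So $m$ closes the
sector.

\medskip\noindent
By compactness finitely many closed sectors cover the circle of directions. They
are nested or have disjoint interiors, and the maximal ones give a circuit. It
involves finitely many strict inequalities, the others holding with a uniform
margin. So it persists for nearby lattices and cosets. On a compact family of
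regular ties we therefore have uniform constants and a uniform $\varepsilon$,
also for nearly equal norms. The circuit can be made smaller by any fixed factor.

\subsection{General case}

\noindent
Cover the circle of directions by finitely many open arcs, each containing at
most one special direction. Do this so that each arc has a non-special direction
$\hat m$ transverse to its closure. If the arc contains the special unit vector
$e$, take $\hat m$ on a side with $|\ell(e)|<1$. Spokes of norm $O(n_2)$ in the
overlaps of the arcs divide the plane into sectors. Across each sector take a
chord $m$ within $3n_2$ of $\pm C_1n_2\hat m$, with $C_1$ large. Join these
chords along the spokes, which are dominant there.

By~\eqref{transverse} a chord is admissible except where it meets a spoke $v$
whose norm agrees with $\|m\|$ up to a factor $1+2\varepsilon$. We can choose $m$
such that these $v$ keep a fixed angle from~$e$. Otherwise, normalizing $n_2=1$,
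there is a sequence of lattices in which every candidate $m$ has a primitive
vector $v$ with $v-\ell(m)e\to0$. If $n_1$ stays away from zero, the limit
lattice has two different primitive vectors on one ray, which is absurd. If
$n_1\to0$, the limit is $\{x\in\Z\}$ for a linear form $x$, and
$\ell(m)x(e)\in\Z\setminus\{0\}$ for all candidates. The candidates fill segments
in adjacent rows. So $\ell$ is a multiple of $x$, and comparing adjacent rows
gives $\ell(e)\in\Z\setminus\{0\}$. This contradicts $|\ell(e)|<1$.

For small $\varepsilon$ the non-admissible points are thus close to a compact
family of regular ties. Detours around them give the required circuit.

\subsection{The path}

\noindent
Call $1/(Dn_2)$ the \emph{size} of a rational point. Two different rational
points have distance at least a constant times $1/(D'n_2)$ and $1/(Dn_2')$, hence
at least a constant times the geometric mean of their sizes. So at scale $r$ only
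boundedly many points have size above $cr$, where $c$ is small and fixed. Choose
a polygon in the middle of the sector that converges to $\Omega_0$ and keeps a
distance comparable to $r$ from these points. We can take it with boundedly many
sides at each scale, of length comparable to $r$, meeting at angles bounded away
from zero.

Consider the lattice of the vectors $(m/K,\;k\cdot(\Omega_0,1)/(Kr))$ with
$k\in\Z^3$. It has covolume $1/(K^3r)$. By the Roth condition its first minimum
is at least $r^{-1/3+o(1)}/K$. By Minkowski's second theorem its covering radius
is at most $r^{-1/3-o(1)}/K$. So for a suitable $K=r^{-1/3+o(1)}$ every side of
the polygon is within $o(r)$ of a resonant line of norm $O(K)$. Replace the sides
by these lines.

At a point where the new polygon is not admissible we have $n_2=O(K)$, and its
size is at most~$cr$. Detours along the circuits give an admissible path in the
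sector, with lines of norm $O(K)$. There are $r^{-o(1)}$ such lines at scale $r$,
as in the proof of lemma~\ref{twist}. Finally subdivide the path at all points
where it is not dominant, and at further rational points so that the edges are
short. \qed

\end{document}
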